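\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\def\R{{\mathbb R}}
\def\G{{\mathcal G}}
\def\W{{\mathcal W}}
\def\T{{\mathcal T}}
\def\E{{\mathcal E}}
\def\Q{{\mathcal Q}}
\def\F{{\mathcal F}}
\def\one{{\bf 1}}
\DeclareMathOperator{\prob}{\mathbb P}
\DeclareMathOperator{\avg}{\mathbb E}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{The Optimal Size of Linear Programs for Joint Object Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Joint object matching asks for consistent maps among $n$ objects, given noisy maps between pairs of them. In the random corruption model each input map is correct with probability $p$ and is otherwise a random permutation. For objects of fixed size, semidefinite programming (SDP) relaxations recover the ground truth for $p$ close to $n^{-1/2}$, whereas the known guarantee for linear programming (LP) relaxations needs $p>0.585$. We determine how large an LP must be at each corruption level. For all $p$ down to a constant multiple of the information-theoretic limit $\sqrt{\log n/n}$, the smallest LP relaxation that recovers the ground truth has $\exp(\Theta(\log n+p^{-2}))$ inequalities. An explicit LP attains this size, and the lower bound holds for every extended formulation. Hence the recovery threshold of polynomial-size LPs has order $1/\sqrt{\log n}$, and matching the SDP takes $\exp(\Theta(n/\log n))$ inequalities. We also determine, up to a factor $\log n$, the order of the largest semidefinite block that a polynomial-size SDP relaxation needs. The lower bound rests on a random linear functional that is positive up to an exponentially small error, which we analyze by means of a dimension-free Harnack inequality.
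\end{abstract}

\section{Introduction}
\label{sec:intro}

Many tasks in computer vision begin by identifying the same features across a collection of images or shapes. Maps computed for each pair separately contain errors and contradict one another, and \emph{joint object matching} is the problem of replacing them by consistent maps. The problem is NP-hard. SDP relaxations~\cite{HG,CGH} correct a very large number of errors, but they are costly to solve. For this reason De Rosa and Khajavirad~\cite{DK} introduced LP relaxations, and they raised the question of identifying the most efficient convex relaxations of the problem. We answer this question for objects with a fixed number of elements, measuring efficiency by the size of the formulation.

\subsection{Problem statement}

We work with \emph{permutation group synchronization}, in which each of $n\ge3$ objects has the same $d\ge2$ elements, listed in an unknown order. A \emph{collection} $X$ consists of $d\times d$ matrices $X(i,j)$, $1\le i<j\le n$. Setting $X(i,i)=I_d$ and $X(j,i)=X(i,j)^T$, we also regard it as a symmetric matrix of order $nd$. The collection is \emph{consistent} if $X(i,j)=Y(i)Y(j)^T$ for some permutation matrices $Y(1),\dots,Y(n)$. Given input permutation matrices $X^{\rm in}(i,j)$, the consistent collections nearest to the input in Frobenius norm are those that maximize
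\[
\val(X):=\sum_{i<j}\langle X^{\rm in}(i,j),X(i,j)\rangle .
\]

\subsection{LP and SDP relaxations}

We say that a set has \emph{type} $(R,k)$ if it can be written as
\begin{equation}\label{lift}
\{\pi(y):\ M_\ell(y)\succeq0,\ \forall \ell\in[R]\}.
\end{equation}
Here $y$ ranges over an affine space of any finite dimension, the maps $\pi$ and $M_\ell$ are affine, and each $M_\ell(y)$ is a symmetric matrix of order at most $k$. A \emph{relaxation} is such a set that contains all consistent collections. It may depend on $n$, $d$ and the corruption level, but the input enters only through the objective. When $k=1$ we speak of an \emph{LP relaxation of size $R$}. This is the usual model of extended formulations: auxiliary variables and equations are free, and no symmetry is assumed.

The basic LP of~\cite{DK} has size $O(n^3d^3)$. For fixed $d$ its size stays polynomial after adding all inequalities proposed in~\cite{DK}, or after a fixed number of Sherali--Adams rounds. The SDP of~\cite{HG} has one block of order $nd$ in addition to linear constraints.

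\subsection{Recovery guarantees under stochastic models}

The \emph{random corruption model} starts from a consistent collection $\bar X$, the ground truth. Independently for each $i<j$, the map $X^{\rm in}(i,j)$ equals $\bar X(i,j)$ with probability $p$, and is otherwise a uniformly random permutation matrix. A relaxation \emph{recovers} the ground truth if $\bar X$ is the only maximizer of $\val$ over it.

Chen, Guibas and Huang~\cite{CGH} showed that an SDP relaxation succeeds with high probability when $p\ge C\log^2(nd)/\sqrt n$. Ling~\cite{Ling} obtained the condition $p\ge C\sqrt{\log(nd)/n}$ for a spectral method; for fixed $d$ no estimator improves on this order~\cite{CSG}. De Rosa and Khajavirad~\cite{DK} proved that their basic LP succeeds when $p>0.585$, and left open how much stronger LPs can gain. For the related problem of community detection, Del Pia, Khajavirad and Kunisky~\cite{DKK} showed that the metric LP falls short of the SDP. A result about one LP says little about the others, however: O'Donnell and Schramm~\cite{OS} found that Sherali--Adams LPs can reproduce bounds that were believed to require eigenvalues.

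Lower bounds against all LPs are known for approximating constraint satisfaction problems in the worst case~\cite{CLRS,KMR}, and nearly exponential bounds now hold for SDPs as well~\cite{KL}. On random inputs there are LP lower bounds for stable sets~\cite{BFP} and for refuting constraint satisfaction problems~\cite{BR}. The closest result to ours is due to Fawzi~\cite{Faw}. He proved that a polytope which contains the $n\times n$ density matrices, and has at most twice their Gaussian width, has extension complexity $\exp(\Omega(n^{1/3}))$. Song and Parrilo~\cite{SP} extended this to small semidefinite blocks.

\subsection{Our contribution}

Let $R_d(n,p)$ be the least size of an LP relaxation that, for every ground truth, achieves recovery with probability at least $1/2$. Our main result, Theorem~\ref{main}, states that for fixed $d$
\[
\log R_d(n,p)=\Theta\Big(\log n+\frac1{p^2}\Big),\qquad C\sqrt{\frac{\log n}{n}}\le p\le1 .
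\]
Thus a polynomial-size LP can recover the ground truth if and only if $p=\Omega(1/\sqrt{\log n})$. At the lower end of the range a polynomial-size SDP still succeeds, while LPs need $\exp(\Theta(n/\log n))$ inequalities. The bounds also quantify how far the SDP can be decomposed: with polynomially many constraints, blocks of order $O(p^{-2})$ suffice, and a block of order $\Omega(p^{-2}/\log n)$ is necessary.

Most of the work is in the lower bound. Its proof also determines the least Gaussian width of an LP relaxation of the cut polytope of a given size, and it raises Fawzi's bound to $\exp(\Omega(n))$.

Section~\ref{sec:lp} defines the relaxations that attain the upper bounds, and Section~\ref{sec:upper} proves their recovery guarantee. Section~\ref{sec:lower} proves the lower bound and the main theorem. Section~\ref{appendix} contains the proof of the Harnack inequality and the result on Gaussian width. Throughout, $c$ and $C$ denote positive absolute constants that may change between occurrences.

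\section{Linear programming relaxation}
\label{sec:lp}

We impose consistency on small overlapping sets of objects. Such decompositions were used for matching by Hu, Huang, Thibert and Guibas~\cite{HHTG}, and local distributions are a familiar tool for dense cut problems~\cite{VK}. To reach the optimal size we use only polynomially many sets.

Fix $m\in[n]$ and partition $[n]$ into $\nu=\lfloor n/m\rfloor$ groups $V_1,\dots,V_\nu$ of at most $2m$ objects each. Let
\[
\F:=\{V_a\cup V_b\cup\{h\}:\ a,b\in[\nu],\ h\in[n]\}.
\]
For $S\in\F$, let $X[S]$ be the principal submatrix of $X$ on the objects in $S$. For $\sigma\in[d]^S$, let $\one_\sigma\in\{0,1\}^{S\times[d]}$ be the indicator vector of $\{(i,\sigma_i):i\in S\}$. Our LP is
\begin{align*}\label{LPm}\tag{LP$_m$}
\max\quad&\val(X)\\
{\rm s.t.}\quad&X(i,j)\one=\one,\quad X(i,j)^T\one=\one,&&\forall\, 1\le i<j\le n,\\
&X[S]=\sum_{\sigma\in[d]^S}y^S_\sigma\,\one_\sigma\one_\sigma^T,\quad y^S\ge0,&&\forall S\in\F .
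\end{align*}
We analyze it through the following SDP:
\begin{align*}\label{SDPm}\tag{SDP$_m$}
\max\quad&\val(X)\\
{\rm s.t.}\quad&X(i,j)\one=\one,\quad X(i,j)^T\one=\one,\quad X(i,j)\ge0,&&\forall\, 1\le i<j\le n,\\
&X[S]\succeq0,&&\forall S\in\F .
\end{align*}

\begin{proposition}\label{valid}
Problem~\eqref{LPm} is an LP relaxation of size at most $n^3d^{4m+1}$. Every $X$ feasible for it is feasible for Problem~\eqref{SDPm}, which has type $(n^3+n^2d^2,(4m+1)d)$.
\end{proposition}

\begin{proof}
If $X$ is consistent, then $X[S]=YY^T$, where $Y$ stacks the matrices $Y(i)$, $i\in S$. Each column of $Y$ has the form $\one_\sigma$, so $X$ is feasible for~\eqref{LPm}. The matrices $\one_\sigma\one_\sigma^T$ are nonnegative and positive semidefinite, and every pair of objects lies in a member of $\F$. This gives the inclusion. The counts follow from $|\F|\le n^3$ and $|S|\le4m+1$.
\end{proof}

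\section{Recovery for permutation group synchronization}
\label{sec:upper}

The next theorem shows that groups of $O(d/p^2)$ objects are enough.

\begin{theorem}\label{upper}
There is an absolute constant $C_1$ such that, if
\[
p\ge C_1\Big(\sqrt{d/m}+\sqrt{\log n/n}\Big),
\]
then Problems~\eqref{LPm} and~\eqref{SDPm} recover the ground truth with probability at least $1-1/n$.
\end{theorem}

At this group size an individual set $S$ need not determine its own part of the ground truth. We therefore bound the errors object by object and average them over $\F$. We first derive a deterministic condition and then verify it in the random model. After relabeling the elements of each object, we may assume that $\bar X(i,j)=I_d$ for all $i,j$.

\subsection{A deterministic condition for recovery}

Define the centered input by $\Xi(i,i)=0$ and
\[
\Xi(i,j):=X^{\rm in}(i,j)-pI_d-\frac{1-p}{d}\one\one^T,\qquad i\ne j .
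\]
Let $\Xi_{ab}$ be the matrix with blocks $\Xi(i,j)$, $i\in V_a$, $j\in V_b$. Write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{\max}$ for the largest absolute value of an entry. For $i\in V_a$ put
\[
\delta_i^b:=\Big\|\sum_{j\in V_b}\Xi(i,j)\Big\|_{\max},\qquad
\eta_i:=\sum_{b\in[\nu]}\big(\|\Xi_{ab}\|+2\delta_i^b\big).
\]

\begin{lemma}\label{determ}
If $\max_i\eta_i<pn/2$, then $\bar X$ is the unique optimal solution of Problem~\eqref{SDPm}.
\end{lemma}

\begin{proof}
Let $X$ be feasible and set $e_{ij}=d-\tr X(i,j)\ge0$. The entries of $X(i,j)-I_d$ sum to zero, and their absolute values sum to $2e_{ij}$. Hence
\begin{equation}\label{gap}
2\big(\val(\bar X)-\val(X)\big)=p\sum_{i,j}e_{ij}-\sum_{i,j}\langle\Xi(i,j),X(i,j)-I_d\rangle .
\end{equation}
Fix $a,b,h$. For $i,j\in V_a\cup V_b\cup\{h\}$ we can factor $X(i,j)=U_iU_j^T$. The matrices $W_i=U_i-U_h$ satisfy $\|W_i\|_F^2=2e_{ih}$ and
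\[
X(i,j)-I_d=W_iW_j^T+(X(i,h)-I_d)+(X(h,j)-I_d).
\]
We bound the first term with the operator norm and the inequality of arithmetic and geometric means, and the other two entrywise. This gives
\[
\sum_{i\in V_a,\,j\in V_b}\langle\Xi(i,j),X(i,j)-I_d\rangle
\le\sum_{i\in V_a}\big(\|\Xi_{ab}\|+2\delta_i^b\big)e_{ih}
+\sum_{j\in V_b}\big(\|\Xi_{ab}\|+2\delta_j^a\big)e_{jh}.
\]
Summing over $a,b$ shows that the last sum in~\eqref{gap} is at most $2\sum_i\eta_ie_{ih}$. Averaging over $h\in[n]$, we find that~\eqref{gap} is at least $(p-\frac2n\max_i\eta_i)\sum_{i,j}e_{ij}$. This is positive unless $X=\bar X$.
\end{proof}

\subsection{Recovery under the random corruption model}

\begin{proof}[Proof of Theorem~\ref{upper}]
Consider $N$ random variables, each a sum of independent centered bounded terms whose squared bounds add up to at most $v$. By Hoeffding's inequality, their maximum is at most $\sqrt{2v\log(2Nn^2)}$ with probability at least $1-1/(2n^2)$. We use this twice. Note that the $\Xi(i,j)$, $i<j$, are independent and centered, with $\|\Xi(i,j)\|_{\max}\le1$ and $\|\Xi(i,j)\|\le2$.

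First fix $i$. Choosing an entry and a sign for each $b$ expresses $\sum_b\delta_i^b$ as such a maximum, with $N=(2d^2)^\nu$ and $v=n$.

Next fix $a$. We have $\|\Xi_{ab}\|\le2\max u_b^T\Xi_{ab}w_b$, where $u_b$ and $w_b$ range over $\frac14$-nets of the unit spheres, each with at most $9^{2md}$ points~\cite[Chapter~4]{Ver}. In $\sum_bu_b^T\Xi_{ab}w_b$, the block $\Xi(i,j)$ contributes at most $2\|u_{b,i}\|\|w_{b,j}\|$ in absolute value, and each unordered pair occurs at most twice. So we may take $N=9^{4md\nu}$ and $v=8\nu$.

Since $\nu\le n/m$, a union bound over $i$ and $a$ yields
\[
\max_i\eta_i\le C\big(n\sqrt{d/m}+\sqrt{n\log n}\big)
\]
with probability at least $1-1/n$. Lemma~\ref{determ} and Proposition~\ref{valid} finish the proof.
\end{proof}

\section{Limits of recovery for arbitrary relaxations}
\label{sec:lower}

We now show that no other formulation does substantially better.

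\begin{theorem}\label{lower}
There are absolute constants $c_2,C_2>0$ with the following property. Consider any relaxation of type $(R,k)$ and any ground truth $\bar X$. If
\[
p\le\frac{c_2}{d\sqrt{k\log(nRk)}},
\]
then with probability at least $1-C_2d/n$ the relaxation contains a point $X$ with $\val(X)>\val(\bar X)$.
\end{theorem}

Together with Theorem~\ref{upper}, this gives our main result.

\begin{theorem}\label{main}
For every $d\ge2$ there are $c_d,C_d>0$ such that, for all sufficiently large $n$ and all $p$ with $2C_1\sqrt{\log n/n}\le p\le1$,
\[
c_d\big(\log n+p^{-2}\big)\le\log R_d(n,p)\le C_d\big(\log n+p^{-2}\big).
\]
\end{theorem}

To prove Theorem~\ref{lower} we construct a feasible point that is correlated with the noise. Let $H$ be a symmetric Gaussian matrix. If $I_n+\beta H$ were a covariance matrix, the signs of the corresponding Gaussian vector would produce such a point, but this requires $\beta=O(n^{-1/2})$. We take $\beta$ of order $K^{-1/2}$ instead, expand the Gaussian expectation formally in $H$, and truncate the expansion at degree $K$. The task is to show that the resulting functional is nonnegative on each fixed nonnegative function, up to an error $e^{-cK}$. We do so by gradually exchanging $H$ for a centered sum of at most $K$ random rank-one matrices, for which the covariance matrix is genuine.

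Using a low-degree function of the input as a candidate solution is the idea of pseudocalibration~\cite{BHK}, which was applied to extended formulations in~\cite{BR}. Our expansion consists of Wick powers of a Gaussian quadratic form; these also appear in Wang's work on the vector-in-subspace problem~\cite{Wang}. Exchanging small Gaussian increments one at a time is a form of Lindeberg's method, used for polynomial threshold functions in~\cite{Kane,KM}. Here the usual error estimates would be too weak. The main point is to bound the error of each exchange by the \emph{negative parts} of the functional, so that it remains exponentially small.

\subsection{Gaussian preliminaries}

For a random variable, $\|\cdot\|_\alpha$ denotes the $L^\alpha$ norm. We write $t^-=\max\{-t,0\}$ and $\phi(t)=(t^-)^2$. We use two standard facts; see~\cite{Jan}.

\begin{itemize}
\item[(G1)] Let $Y,Y'$ be jointly Gaussian vectors whose coordinate pairs $(Y_a,Y'_a)$ are independent and have a common correlation $\rho\ge0$. The map $f(Y)\mapsto\avg[f(Y)\mid Y']$ sends the Hermite component of degree $j$ to a component of degree $j$, and multiplies its $L^2$ norm by $\rho^j$. By Nelson's hypercontractive inequality,
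\[
\|\avg[f(Y)\mid Y']\|_{\alpha'}\le\|f(Y)\|_\alpha
\quad\text{if } 1<\alpha\le\alpha' \text{ and } \rho^2\le\frac{\alpha-1}{\alpha'-1}.
\]
In particular, a component $Q$ of degree two satisfies $\|Q\|_4\le3\|Q\|_2$.

\item[(G2)] Let $L_1,\dots,L_N$ be partial derivative operators of positive order, let $r$ be a polynomial, and let $g\sim\mathcal N(0,vI_N)$. By the generating function of the Hermite polynomials, the component of degree $j$ of the random variable
\[
\Big(\exp\Big(\sum_ag_aL_a-\frac v2\sum_aL_a^2\Big)r\Big)(0)
\]
has second moment $\frac{v^j}{j!}\sum_{a_1,\dots,a_j}(L_{a_1}\cdots L_{a_j}r(0))^2$. The components of degree zero and one are $r(0)$ and $\sum_ag_aL_ar(0)$.
\end{itemize}

The next lemma is a Harnack inequality for martingales that may change sign. Its constant depends neither on the dimension nor on the degree. We prove it in Section~\ref{app:harnack}.

\begin{lemma}\label{harnack}
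Let $B$ be a standard Brownian motion in $\R^N$. Let $U_t=u(B_t,t)$ be a martingale, where $u$ is a polynomial and $U_0\le0$. For an integer $K\ge3$ define $\E\ge0$ by
\[
\E^2:=\sum_{t=1}^Ke^{-2t}\avg\phi(U_t)+e^{-2K}\avg U_K^2 .
\]
Then $\|U_{1/4}\|_2\le C\E$.
\end{lemma}

\subsection{An almost positive functional}

Let $B_s$ be an $n\times n$ matrix of independent standard Brownian motions. Let $z\sim\mathcal N(0,\lambda I_n)$, where $\lambda\in(0,\frac12]$ is chosen in Lemma~\ref{step}. On polynomials in $n$ variables define the random operators
\[
\G_s:=\exp\Big(\sum_{i,j}B_s(i,j)\partial_i\partial_j-\frac s2\Delta^2\Big),\quad
\T_z:=\exp\Big(z\cdot\nabla-\frac\lambda2\Delta\Big),\quad
\W:=\frac{\T_z+\T_{-z}}2,
\]
where $\Delta$ is the Laplacian. The series terminate, and the operators commute and do not raise degrees. Recall that $e^{z\cdot\nabla}$ is translation by $z$, and that $e^{v\Delta/2}$ is convolution with $\mathcal N(0,vI_n)$ for $v\ge0$.

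Let $|r|_j^2=\sum_{i_1,\dots,i_j}(\partial_{i_1}\cdots\partial_{i_j}r(0))^2$ and $N_v(r)=\sum_j\frac{v^j}{j!}|r|_j^2$. Since $\sum_{i,j}(\partial_i\partial_j)^2=\Delta^2$, the process $\G_sr(0)$ is a martingale whose quadratic variation has density $|\G_sr|_2^2$. By (G2),
\begin{equation}\label{Gnorm}
\avg(\G_sr(0))^2=\sum_j\frac{s^j}{j!}|r|_{2j}^2 .
\end{equation}
Applying (G2) to all derivatives of $r$ and using the binomial theorem, we get $\avg N_v(\T_zr)=N_{v+\lambda}(r)$. Hence, by convexity,
\begin{equation}\label{Wnorm}
\avg N_v(\W r)\le N_{v+\lambda}(r).
\end{equation}

The following lemma compares the rate at which $\G_s$ creates negative values with the effect of one application of $\W$.

\begin{lemma}\label{step}
There are absolute constants $\lambda\in(0,\frac12]$ and $A\ge1$ such that, for every polynomial $r$ and every integer $K\ge3$,
\[
|r|_2^2\,1_{\{r(0)<0\}}\le A\big(\avg\phi(\W r(0))-\phi(r(0))\big)+\tfrac14\E(r)^2,
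\]
where $\E(r)$ is the quantity $\E$ of Lemma~\ref{harnack} for $U_t=\G_tr(0)$.
\end{lemma}

\begin{proof}
If $r(0)\ge0$ there is nothing to prove, so let $r(0)<0$. The centered variable $Y=\W r(0)-r(0)$ is the sum of the components of $\T_zr(0)$ of degrees $2,4,\dots$. Write $Y=Q+Y'$, where $Q$ is the component of degree two. By (G2), $\avg Q^2=\lambda^2|r|_2^2/2$. By (G2),~\eqref{Gnorm} and Lemma~\ref{harnack},
\[
\avg Y'^2=\sum_{j\ge2}\frac{\lambda^{2j}}{(2j)!}|r|_{2j}^2
\le(2\lambda)^4\sum_j\frac{4^{-j}}{j!}|r|_{2j}^2\le C\lambda^4\E(r)^2 .
\]
H\"older's inequality gives $\|Q\|_2^3\le\|Q\|_1\|Q\|_4^2$. With (G1) this yields $\|Q\|_2\le9\|Q\|_1=18\avg Q^-$. Since $Q^-\le Y^-+|Y'|$, we obtain
\[
\lambda^2|r|_2^2\le C\avg\phi(Y)+C\lambda^4\E(r)^2 .
\]
For $a\le0$ and all real $y$ we have $\phi(a+y)\ge\phi(a)+2ay+\phi(y)$. This is an equality for $y\le0$, and it follows from convexity for $y>0$. Therefore $\avg\phi(Y)\le\avg\phi(\W r(0))-\phi(r(0))$. Now divide by $\lambda^2$ and fix $\lambda$ so small that $C\lambda^2\le\frac14$.
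\end{proof}

\begin{proposition}\label{functional}
There are absolute constants $\gamma,c_0\in(0,1)$ with the following property. For all $n$ and all integers $K\ge3$, there are independent standard Gaussians $H_{ij}$, $1\le i<j\le n$, and a linear map $T$ from real functions on $\{\pm1\}^n$ to random variables on the same probability space, such that:
\begin{itemize}
\item[(i)] $T1=1$ and $\|Tf\|_2\le\max|f|$;
\item[(ii)] if $0\le f\le1$, then $\avg\phi(Tf)\le Ce^{-\gamma K/2}$;
\item[(iii)] the variables $\xi_{ij}:=T(x_ix_j)$ are centered, and $\|\xi_{ij}-\beta H_{ij}\|_2\le1/K$, where $\beta:=c_0/\sqrt K$;
\item[(iv)] $(\xi_{ij},H_{ij})$ and $(\xi_{i'j'},H_{i'j'})$ are independent whenever $\{i,j\}\cap\{i',j'\}=\emptyset$.
\end{itemize}
\end{proposition}

\begin{proof}
Define $\gamma$ by $Ae^\gamma=A+\frac14$. Let $g\sim\mathcal N(0,3KI_n)$, and let $f_\le(g)$ be the orthogonal projection of $f(\sgn g)$ onto the polynomials in $g$ of degree at most $2K$. Set
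\[
q:=e^{3K\Delta/2}f_\le,\qquad Tf:=\G_{\gamma K/2}\,q(0).
\]
Then $T$ is linear and $T1=1$. Assume from now on that $|f|\le1$. Since $f_\le(g)=(e^{g\cdot\nabla-3K\Delta/2}q)(0)$, fact (G2) gives $N_{3K}(q)\le1$.

Let $\W_1,\dots,\W_K$ be independent copies of $\W$, independent of $B$ and built from vectors $z_1,\dots,z_K$. For $s\in[0,2K]$ and $l\in\{0,\dots,K\}$ put
\[
r_{s,l}:=\G_s\W_1\cdots\W_l\,q,\qquad F(s,l):=\avg\phi(r_{s,l}(0)).
\]

\emph{Proof of (i).} We have $s^j/j!\le(2js)^j/(2j)!$. So if $\deg r\le2K$ and $s\le2K$, the sum~\eqref{Gnorm} is at most $N_{2K}(r)$. With~\eqref{Wnorm} we get
\begin{equation}\label{apriori}
\avg r_{s,l}(0)^2\le N_{2K+l\lambda}(q)\le1 .
\end{equation}
This contains (i).

\emph{Proof of (ii).} Let $f\ge0$. We begin with $s=0$, where only the truncation can cause negative values. The variable $r_{0,l}(0)$ is the average, over $\epsilon\in\{\pm1\}^l$, of
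\[
(e^{-l\lambda\Delta/2}q)(y_\epsilon)=\avg[f_\le(y_\epsilon+g')\mid y_\epsilon],\qquad y_\epsilon:=\sum_{t\le l}\epsilon_tz_t,
\]
where $g'\sim\mathcal N(0,(3K-l\lambda)I_n)$ is independent of the rest. With $f\circ\sgn$ in place of $f_\le$, the conditional expectation would be nonnegative. The difference of these two functions has only components of degree above $2K$, and the squared correlation of $y_\epsilon$ and $y_\epsilon+g'$ is $l\lambda/(3K)\le\frac16$. By (G1) and the convexity of $\phi$,
\begin{equation}\label{initial}
F(0,l)\le6^{-2K}\le e^{-2K}.
\end{equation}

Next we let $s$ grow. The function $\phi$ is $C^1$, with $\phi''=2\cdot1_{(-\infty,0)}$ in the weak sense. By It\^o's formula, $F(\cdot,l)$ is absolutely continuous, and almost everywhere
\[
\partial_sF(s,l)=\avg\big[|r_{s,l}|_2^2\,1_{\{r_{s,l}(0)<0\}}\big].
\]
Let $s\le K$ and $l<K$. Apply Lemma~\ref{step} conditionally on $r_{s,l}$, with fresh copies of $\G_t$ and $\W$. Because the operators commute, $\G_tr_{s,l}$ is distributed as $r_{s+t,l}$, and $\W r_{s,l}$ as $r_{s,l+1}$. Using~\eqref{apriori} for the last term of $\E^2$, we obtain
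\begin{equation}\label{ode}
\partial_sF(s,l)+AF(s,l)\le AF(s,l+1)+\frac14\sum_{t=1}^Ke^{-2t}F(s+t,l)+e^{-2K}.
\end{equation}

We conclude with a maximum principle. Let $\Gamma$ be the maximum of $e^{-s-\gamma l}F(s,l)$ over $[0,2K]\times\{0,\dots,K\}$. By the choice of $\gamma$, the right-hand side of~\eqref{ode} is at most $(A+\frac12)\Gamma e^{s+\gamma l}+e^{-2K}$. Multiply by $e^{As}$, integrate, and use~\eqref{initial}. For $s\le K$ and $l<K$ this gives
\[
F(s,l)\le\frac{A+1/2}{A+1}\,\Gamma e^{s+\gamma l}+2e^{-2K}.
\]
If the maximum is attained at such a point, then $\Gamma\le4(A+1)e^{-2K}$. Otherwise it is attained with $s>K$ or $l=K$, and then $\Gamma\le e^{-\gamma K}$ by~\eqref{apriori}. In both cases
\[
\avg\phi(Tf)=F(\gamma K/2,0)\le e^{\gamma K/2}\Gamma\le Ce^{-\gamma K/2}.
\]

\emph{Proof of (iii) and (iv).} Let $f=x_ix_j$. Then $q(0)=0$, and Gaussian integration by parts gives
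\[
\partial_a\partial_bq(0)=(3K)^{-2}\avg\big[\sgn(g_ig_j)\,(g_ag_b-3K1_{\{a=b\}})\big].
\]
This equals $2/(3\pi K)$ if $\{a,b\}=\{i,j\}$, and zero otherwise. So the component of degree one of $Tf$ is $\beta H_{ij}$, where
\[
H_{ij}:=\frac{B_{\gamma K/2}(i,j)+B_{\gamma K/2}(j,i)}{\sqrt{\gamma K}},\qquad c_0:=\frac{2\sqrt\gamma}{3\pi}.
\]
The higher components have total second moment
\[
\sum_{j'=2}^K\frac{(\gamma K/2)^{j'}}{j'!}|q|_{2j'}^2
\le N_{3K}(q)\max_{2\le j'\le K}\Big(\frac{j'}{9K}\Big)^{j'}\le\frac1{K^2},
\]
because the maximum is attained at $j'=2$. Finally, $q$ involves only the variables $i$ and $j$. Hence $\xi_{ij}$ and $H_{ij}$ depend only on the principal submatrix of $B$ on $\{i,j\}$, which proves (iv).
\end{proof}

\subsection{A feasible point for every small relaxation}

We apply $T$ to the slacks of the constraints, and repair the remaining violations by mixing with a fixed feasible point.

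\begin{lemma}\label{feasible}
Let $\Q\subseteq\R^{\binom n2}$ have type $(R,k)$ and contain $(x_ix_j)_{i<j}$ for every $x\in\{\pm1\}^n$. If $K\ge Ck\log(nRk)$, then there is a deterministic $\xi^*\in\Q$ with entries in $[-1,1]$ such that $(\xi+\xi^*)/2\in\Q$ with probability at least $1-1/n$.
\end{lemma}

\begin{proof}
Write $\Q$ as in~\eqref{lift}. For each $x$ choose a feasible $y(x)$ with $\pi(y(x))=(x_ix_j)_{i<j}$. The tuples $(M_\ell(y(x)))_{\ell\in[R]}$ span a polytope of dimension at most $D:=Rk^2$. Its centroid is $M^*=(M_\ell(y^*))_\ell$ for some convex combination $y^*$ of the points $y(x)$. Put $\xi^*=\pi(y^*)$.

By the Minkowski--Radon theorem (see~\cite{Sch}), for every point $M$ of this polytope, $M^*-(M-M^*)/D$ also belongs to it. With $\Lambda=D+1$ it follows that
\[
0\preceq M_\ell(y(x))\preceq\Lambda M_\ell(y^*)\qquad\text{for all }x,\ell .
\]
In particular, on the affine hull of the $y(x)$, the matrix $M_\ell$ vanishes on the kernel of $M_\ell(y^*)$. We only use points of this affine hull. After removing the kernel and applying a congruence, we may therefore assume that $M_\ell(y^*)=I$.

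Let $\tilde y=\sum_xT(1_{\{x\}})\,y(x)$. This is an affine combination, as $T1=1$. Thus $\pi(\tilde y)=\xi$, and $M_\ell(\tilde y)$ is obtained by applying $T$ to each entry of $x\mapsto M_\ell(y(x))$. By Proposition~\ref{functional}(i), $\avg\|M_\ell(\tilde y)\|_F^2\le k^2\Lambda^2$. So with probability at least $1-1/(2n)$, all the matrices $M_\ell(\tilde y)$ have norm at most $L:=k\Lambda\sqrt{2nR}$. By Proposition~\ref{functional}(ii), for each fixed unit vector $w$,
\[
\prob\big(w^TM_\ell(\tilde y)w<-\tfrac12\big)\le C\Lambda^2e^{-\gamma K/2}.
\]
Take a union bound over $\ell$ and over a $1/(4L)$-net of the unit sphere with at most $(9L)^k$ points. By the assumption on $K$, the total probability is at most $1/(2n)$. Passing from a unit vector to the nearest point of the net changes the quadratic form by at most $\frac12$. Hence, with probability at least $1-1/n$, we have $M_\ell(\tilde y)\succeq-I$ for all $\ell$, and then $(\tilde y+y^*)/2$ is feasible.
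\end{proof}

\subsection{Failure of recovery under the random corruption model}

\begin{proof}[Proof of Theorem~\ref{lower}]
Relabeling elements preserves the model and the type of a relaxation, so assume that $\bar X(i,j)=I_d$. Let $w=(1,-1,0,\dots,0)^T\in\R^d$, and let $\tau=I_d-ww^T$ be the transposition of the first two elements. For $\zeta\in\R^{\binom n2}$ define
\[
X^\zeta(i,j):=I_d-\frac{1-\zeta_{ij}}2\,ww^T .
\]
If $\zeta_{ij}=x_ix_j$, then $X^\zeta$ is consistent: take $Y(i)=I_d$ when $x_i=1$, and $Y(i)=\tau$ otherwise. Let $\Q$ be the set of all $\zeta$ for which $X^\zeta$ lies in the relaxation. It arises by adding linear equations, so it has type $(R,k)$.

If $k\log(nRk)>2n$, replace $\Q$ by the convex hull of the points $(x_ix_j)_{i<j}$. This is a subset of type $(2^n,1)$, and the hypothesis on $p$ still holds for these parameters. We can thus apply Lemma~\ref{feasible} with $K=\lceil Ck\log(nRk)\rceil=O(n)$, where $C$ is large enough that $1/K\le\beta/4$.

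We couple the input with $H$ as follows. Draw uniform permutation matrices $P_{ij}$, independently of each other and of $B$. Let $P'_{ij}=\tau P_{ij}$ if $H_{ij}\,w^TP_{ij}w<0$, and $P'_{ij}=P_{ij}$ otherwise. The involution $P\mapsto\tau P$ changes the sign of $w^TPw$, so the $P'_{ij}$ are again independent and uniform. Using independent coins, set $X^{\rm in}(i,j)=I_d$ with probability $p$, and $X^{\rm in}(i,j)=P'_{ij}$ otherwise. This is the random corruption model.

The number $a_{ij}:=w^TX^{\rm in}(i,j)w$ equals $2$ in the first case and $|w^TP_{ij}w|\sgn H_{ij}$ in the second. In particular $\avg a_{ij}=2p$, and $|a_{ij}|$ is independent of $B$. For $\zeta=(\xi+\xi^*)/2$ we have
\[
4\big(\val(X^\zeta)-\val(\bar X)\big)=\Sigma_1-\Sigma_2,\qquad
\Sigma_1:=\sum_{i<j}a_{ij}\xi_{ij},\quad\Sigma_2:=\sum_{i<j}a_{ij}(2-\xi^*_{ij}).
\]
Let $\mu=\avg|w^TP_{ij}w|$. Since $|w^TP_{ij}w|\le2$ and $\avg(w^TP_{ij}w)^2=4/(d-1)$, we have $\mu\ge2/d$. For small enough $c_2$ the hypothesis therefore gives $p\le\mu\beta/48\le\frac12$. By Proposition~\ref{functional}(iii),
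\[
\avg[a_{ij}\xi_{ij}]=(1-p)\mu\avg[\xi_{ij}\sgn H_{ij}]
\ge\frac\mu2\Big(\beta\sqrt{2/\pi}-\frac1K\Big)\ge\frac{\mu\beta}4 .
\]
Each term of $\Sigma_2$ has mean at most $6p$. Hence $\avg[\Sigma_1-\Sigma_2]\ge\binom n2\mu\beta/8$.

Moreover, $\avg a_{ij}^2\le4p+2\mu\le3\mu$ and $\avg\xi_{ij}^2\le2\beta^2$. Terms of $\Sigma_1$ with disjoint index pairs are independent, so $\Var\Sigma_1\le Cn^3\mu\beta^2$. The terms of $\Sigma_2$ are independent, so $\Var\Sigma_2\le Cn^2\mu$. By Chebyshev's inequality and $\beta^{-2}=O(n)$,
\[
\prob(\Sigma_1\le\Sigma_2)\le\frac C{n\mu}+\frac C{n^2\mu\beta^2}\le\frac{Cd}n .
\]
By Lemma~\ref{feasible}, $X^\zeta$ lies in the relaxation with probability at least $1-1/n$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For the upper bound take $m=\lceil4C_1^2d/p^2\rceil$, which is at most $n$ for large $n$. Theorem~\ref{upper} and Proposition~\ref{valid} give $R_d(n,p)\le n^3d^{4m+1}$.

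For the lower bound consider an LP relaxation that attains $R=R_d(n,p)$. For large $n$, Theorem~\ref{lower} gives $\log(nR)\ge c_2^2/(dp)^2$. In addition, each of the $(d!)^{n-1}$ consistent collections is the unique maximizer of some objective. These collections thus come from distinct nonempty faces of a polyhedron defined by $R$ inequalities. There are at most $2^R$ such faces, so $R\ge n-1$. The two estimates together prove the claim.
\end{proof}

\begin{remark}
Fix $d$ and let $p$ be as in Theorem~\ref{main}. By Theorem~\ref{upper}, polynomially many blocks of order $O(p^{-2})$ suffice for recovery. By Theorem~\ref{lower}, every polynomial-size SDP relaxation that achieves recovery has a block of order $\Omega(p^{-2}/\log n)$. A second-order cone of dimension $D$ has type $(D,2)$. Hence polynomial-size second-order cone relaxations have the same threshold $\Theta(1/\sqrt{\log n})$ as LPs.
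\end{remark}

\begin{remark}
Theorem~\ref{lower} also covers relaxations of the joint matching polytope of~\cite{DK}, which allows partial maps. Such a relaxation contains all consistent collections of permutations, and on the points $X^\zeta$ its objective differs from $-2\val$ by a constant. The theorem likewise covers cutting plane methods whose constraints all come from a fixed family of $R$ valid inequalities. It does not restrict algorithms that solve an LP and then process the fractional solution further.
\end{remark}

Two gaps remain. Our upper and lower bounds on $\log R_d(n,p)$ differ by a factor polynomial in $d$, and our bounds on the block order differ by a factor $\log n$. The optimal size for incomplete map graphs is also left open.

\section{Appendix}
\label{appendix}

\subsection{The Harnack inequality}
\label{app:harnack}

\paragraph{Proof of Lemma~\ref{harnack}.}
We will show that every event $E\in\sigma(B_1)$ of probability $\eta>0$ satisfies
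\begin{equation}\label{weak}
\avg[1_E|U_1|]\le C\eta^{1/4}\E .
\end{equation}
This suffices. Taking $E=\{|U_1|>y\}$ gives $\prob(|U_1|>y)\le(C\E/y)^{4/3}$, and so $\|U_1\|_{5/4}\le C\E$. Since $U_{1/4}=\avg[U_1\mid B_{1/4}]$, fact (G1) with $\rho^2=\frac14$ gives $\|U_{1/4}\|_2\le\|U_1\|_{5/4}$.

\emph{Step 1: two reversed martingales.} For $t\ge3$ define
\[
\psi_t:=\prob(E\mid B_t),\qquad S_t:=\avg[\psi_3^2\mid B_t].
\]
Both are bounded continuous functions of $(B_t,t)$, being Gaussian averages of bounded functions; the function averaged in $S_t$ is itself continuous, which covers $t=3$. By the Markov property they are martingales, as $t$ decreases, for the filtration $\mathcal H_t=\sigma(B_{t'}:t'\ge t)$.

The squared correlation of $B_1$ and $B_t$ is $1/t$. Conditionally on $B_t$, with $t>3$, the squared correlation of $B_1$ and $B_3$ is $\frac{1-3/t}{3(1-1/t)}\le\frac13$. Apply (G1) with exponents $(2,1+t)$, and conditionally with exponents $(\frac43,2)$. We get
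\begin{equation}\label{hyper}
\|\psi_t\|_{1+t}\le\sqrt\eta,\qquad S_t\le\psi_t^{3/2}.
\end{equation}
For $t=3$ the second inequality holds because $\psi_3\le1$.

\emph{Step 2: a barrier.} Put $\theta=e^4\sqrt\eta$ and
\[
Z_t:=\psi_t-\theta-\frac{S_t}{3\sqrt\theta},\qquad
D_t:=Z_t^-\,1_{\{\psi_t<2\theta\}},\qquad\Phi_t:=Z_t+D_t .
\]
If $\psi_t\le\theta$, then $\Phi_t=0$. If $\psi_t>\theta$, then $|\Phi_t|\le|Z_t|\le\theta(\psi_t/\theta)^{3/2}$. As $1+t\ge3$, it follows from~\eqref{hyper} that
\begin{equation}\label{small}
\avg\Phi_t^2\le\theta^2\avg(\psi_t/\theta)^{1+t}\le\theta^2e^{-4t}.
\end{equation}

We claim that $\chi_t:=\avg[\Phi_t\mid\mathcal H_{t+1}]-\Phi_{t+1}$ is nonnegative. Since $Z$ is a reversed martingale, we need $\avg[D_t\mid\mathcal H_{t+1}]\ge D_{t+1}$. This is clear outside the event $\{Z_{t+1}<0,\ \psi_{t+1}<2\theta\}$, so we work on this event. Let $\sigma$ be the largest time in $[t,t+1]$ at which $Z$ vanishes, or $\sigma=t$ if there is none. It is a stopping time in reversed time, and $Z\le0$ on $[\sigma,t+1]$.

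By~\eqref{hyper}, at any time when $\psi=2\theta$ we have $Z\ge(1-2^{3/2}/3)\theta>0$. By continuity, $\psi<2\theta$ throughout $[\sigma,t+1]$. So either $Z_\sigma=0$, or $\sigma=t$ and $D_t=-Z_t$. In both cases $D_t\ge-Z_\sigma$. Optional stopping gives $\avg[D_t\mid\mathcal H_{t+1}]\ge-Z_{t+1}=D_{t+1}$, as claimed.

\emph{Step 3: testing $U$ against the barrier.} Let $t\in\{3,\dots,K-1\}$. The variable $\Phi_t$ is a function of $B_t$, and $U_{t+1}$ is $\mathcal H_{t+1}$-measurable. Hence
\[
\avg[\Phi_tU_t]=\avg[\Phi_tU_{t+1}]=\avg[(\Phi_{t+1}+\chi_t)U_{t+1}]
\ge\avg[\Phi_{t+1}U_{t+1}]-\|\chi_t\|_2\|U_{t+1}^-\|_2 .
\]
By~\eqref{small} and the definition of $\E$, the last product is at most $2\theta e^{-2t}e^{t+1}\E$, and $\avg[\Phi_KU_K]\ge-\theta e^{-K}\E$. Summing over $t$ gives $\avg[\Phi_3U_3]\ge-C\theta\E$. Now $|U_3|=U_3+2U_3^-$, with $\|U_3^-\|_2\le e^3\E$ and $\avg U_3=U_0\le0$. Therefore
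\[
\avg[\Phi_3|U_3|]\ge-C\theta\E,\qquad\avg|U_3|\le C\E .
\]

If $\Phi_3=Z_3$, then $\psi_3+\Phi_3\le2\psi_3-\psi_3^2/(3\sqrt\theta)\le3\sqrt\theta$. Otherwise $\Phi_3=0$ and $\psi_3<2\theta$. Thus $\psi_3\le3\sqrt\theta+2\theta-\Phi_3$ in all cases. Since $|U|$ is a submartingale, we conclude that
\[
\avg[1_E|U_1|]\le\avg[1_E|U_3|]=\avg[\psi_3|U_3|]\le C(\sqrt\theta+\theta)\E\le C\eta^{1/4}\E .
\]
This is~\eqref{weak}. \qed

\subsection{The Gaussian width of LP relaxations}

For $\Q\subseteq\R^{\binom n2}$ let $\omega(\Q)=\avg\sup_{\zeta\in\Q}\langle H,\zeta\rangle$ be its Gaussian width. If $\Q$ contains all points $(x_ix_j)_{i<j}$, this is the expected upper bound that $\Q$ certifies for the Sherrington--Kirkpatrick problem $\max_x\sum_{i<j}H_{ij}x_ix_j$.

\begin{proposition}\label{width}
Let $n$ be large and $n^3\le R\le2^n$. Among the sets of type $(R,1)$ that contain $(x_ix_j)_{i<j}$ for all $x\in\{\pm1\}^n$, the least Gaussian width is $\Theta(n^2/\sqrt{\log R})$.
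\end{proposition}

\begin{proof}
For the upper bound, use the groups of Section~\ref{sec:lp} with $m=\lfloor\frac1{12}\log_2R\rfloor$. Require the restriction of $\zeta$ to each $V_a\cup V_b$ to be a convex combination of points $(x_ix_j)$. This takes at most $n^22^{4m}\le R$ inequalities. Each pair of groups contributes to the width at most the expected maximum of $2^{4m}$ centered Gaussians of variance at most $4m^2$. The total is $O(\nu^2m^{3/2})=O(n^2/\sqrt m)$.

For the lower bound, apply Lemma~\ref{feasible} with $K=\lceil C\log R\rceil=O(n)$, and let $\Omega$ be the event that $(\xi+\xi^*)/2\in\Q$. The variable $Y=\langle H,\xi-\xi^*\rangle$ has mean at least $\frac34\beta\binom n2$. Also $\|Y\|_{4/3}\le C\beta n^2$, because $\|H_{ij}\xi_{ij}\|_{4/3}\le\|H_{ij}\|_4\|\xi_{ij}\|_2$ and $\|\langle H,\xi^*\rangle\|_2\le n$. Since $\xi^*\in\Q$, H\"older's inequality gives
\[
\omega(\Q)=\avg\sup_{\zeta\in\Q}\langle H,\zeta-\xi^*\rangle\ge\tfrac12\avg[Y1_\Omega]
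\ge\tfrac12\big(\avg Y-n^{-1/4}\|Y\|_{4/3}\big)\ge c\beta n^2 .\qedhere
\]
\end{proof}

\begin{remark}
The density matrices have Gaussian width $O(\sqrt n)$ and include the matrices $xx^T/n$. Suppose that a polytope contains them and also has width $O(\sqrt n)$. Its off-diagonal part, multiplied by $n$, then contains all points $(x_ix_j)_{i<j}$ and has width $O(n^{3/2})$. By Proposition~\ref{width}, the polytope has extension complexity $\exp(\Omega(n))$. This is the improvement of~\cite[Theorem~2]{Faw} mentioned in Section~\ref{sec:intro}.
\end{remark}

\end{document}
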